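\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\cN{{\mathcal N}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Rationality of the sharp subelliptic order]
{Sharp subelliptic estimates on real analytic domains: rationality of the order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the $\dbar$-Neumann problem on a pseudoconvex domain with real analytic boundary, we show that the supremum of the orders of subelliptic estimates at a boundary point is a rational number, in every dimension and every form degree. This supremum takes finitely many values along the boundary. For polynomial defining functions it belongs to a finite set depending only on the dimension and the degree, and it is computable. For defining functions which are sums of squares, the supremum is attained. The proofs express the order as the growth exponent of a subanalytic function, by means of a rigidity theorem for holomorphic martingales in a Hermitian quadric.
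\end{abstract}

\maketitle

\section{Introduction}

It is usually much harder to find the best order in a subelliptic estimate than to prove that some estimate holds. For the $\dbar$-Neumann problem, the best order is not determined by the order of contact of complex varieties with the boundary. Nor is there an evident reason for it to be rational. Indeed, Catlin and D'Angelo \cite{CD} showed that every real number in $(0,1/4]$ is the best order for some smooth pseudoconvex domain in $\CC^3$, and also that the estimate may fail at the supremum of the admissible orders. Their polynomial examples have rational orders. This raises the question whether an irrational order can occur on a real analytic boundary, which to our knowledge has remained open.

We show in this paper that it cannot. Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with smooth boundary $b\Omega$, and let $1\le q\le n-1$.

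\begin{defn}
A \emph{subelliptic estimate of order $\eps\in(0,1/2]$} holds on an open set $U$ if
$$
\|u\|_\eps^2\le C\bigl(\|\dbar u\|^2+\|\dbar^*u\|^2+\|u\|^2\bigr)
$$
for all smooth $(0,q)$-forms $u$ in the domain of $\dbar^*$ with support in $U\cap\overline\Omega$, where $\|\cdot\|_\eps$ is the Sobolev norm. For $p\in b\Omega$, the \emph{sharp order} $\eps_q(p)$ is the supremum of the $\eps$ for which such an estimate holds on some neighborhood of $p$, and is $0$ if there is none.
\end{defn}

In its simplest version our result reads as follows.

\begin{quote}
\textbf{Rationality of the sharp order (basic form).}
If $b\Omega$ is real analytic, then the function $\eps_q$ takes finitely many values on $b\Omega$, and they are all rational.
\end{quote}

The local statement is Theorem \ref{rational}. Theorem \ref{uniform} gives uniformity and computability for polynomial boundaries. Theorem \ref{attained} shows that the estimate of order exactly $\eps_q(p)$ holds for defining functions $\Real f_0+\sum|f_j|^2$ with holomorphic $f_j$, a class which contains Kohn's special domains. We do not settle whether the supremum is attained on every real analytic boundary.

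That $\eps_q>0$ on a compact real analytic boundary is due to Kohn \cite{Ko} and Diederich and Forn{\ae}ss \cite{DF}. Catlin \cite{C83,C87} characterized positivity for smooth boundaries by finite type, and we use both his necessary and his sufficient condition. The sharp order is known to be the reciprocal of the type in $\CC^2$ \cite{RS} and, for $q=1$, on convex domains \cite{FS,Mc}. For special domains, Siu \cite{Siu} and Kim and Zaitsev \cite{KiZ} have given effective lower bounds by means of multipliers.

Catlin's two conditions quantify over holomorphic maps and over weight functions, so real analytic geometry does not apply to them directly. We relate both to a condition on polynomial polyhedra of bounded degree, which we call boxes. We proceed in three stages: martingales in an algebraic model in Section \ref{s:mart}, exit times near a smooth boundary in Section \ref{s:exit}, and real analytic boundaries in Section \ref{s:rat}. The main difficulty is that the obstruction to the existence of a weight is a martingale, which need not follow any complex curve for a positive time. It is overcome by Theorem \ref{rigid}, which confines the limiting martingales to affine subspaces of the limiting boundary.

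Several ingredients have classical models. The duality between weights and Jensen measures goes back to Sibony \cite{Si}, and envelopes are built by iterated averaging in \cite{Ed,BS}. Writing a Taylor polynomial as a Hermitian form in holomorphic functions is D'Angelo's method \cite{DA}. The passage from Levi-null vector fields to complex manifolds in Lemma \ref{strata} follows the idea of \cite{DF}.

\subsection{Conventions}

We write $B(a,t)$ for an open ball and $J$ for multiplication by $\sqrt{-1}$. Algebraic sets, Zariski closures and affine spans are always complex. Nash means semialgebraic and real analytic, and we use the basic facts of \cite{BCR} freely. For a real submanifold $S$ we put $HS=TS\cap JTS$. We call $S$ generic in a complex manifold $\Sigma\supset S$ if $TS+JTS=T\Sigma$ along $S$. A real analytic $S$ for which $HS$ has constant rank is locally generic in a unique $\Sigma$, its complexification.

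A \emph{Hermitian polynomial} on $\CC^N$ is a function $h(w)=H((1,w),(1,w))$, with $H$ a Hermitian form on $\CC^{1+N}$. We write $\|h\|$ for the operator norm of $H$. The Levi form of $h$ is constant.

\section{Martingales in a Hermitian quadric}\label{s:mart}

This section treats the algebraic situation which appears when a pseudoconvex boundary is rescaled.

\subsection{Holomorphic martingales}

A \emph{holomorphic martingale} is a bounded continuous martingale $Z=(Z_s)_{s\ge0}$ in $\CC^N$ such that the products of any two of its coordinates are also martingales. Let $[Z]$ be its total quadratic variation. The brackets of the coordinates with their conjugates have a positive semidefinite Hermitian density $C_s$ with respect to $d[Z]$. We call the vectors in the range of $C_s$ the \emph{directions} of $Z$ at time $s$. Statements about directions are meant for $d[Z]$-almost all $s$.

We use two standard facts, see \cite[Chapters V and VI]{RY}.
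\begin{itemize}
\item[(M1)] Let $S$ be a real submanifold. Almost surely, the directions of $Z$ lie in $HS$ at the times when $Z_s\in S$.
\item[(M2)] Let $v$ be a time and let $Y$ be an algebraic set determined by the path up to time $v$. Almost surely, if $v\le s\le s'$ and $Z_{s'}\in Y$, then $Z_s\in Y$.
\end{itemize}
The first follows from the occupation time formula for $g(Z)$, with $g$ a local equation of $S$. The second follows by conditioning at time $v$: for a holomorphic polynomial $f$, the process $f(Z)$ is a time change of planar Brownian motion, for which points are polar.

For the rest of the section fix an algebraic set $V\subset\CC^N$, an open ball $B$, and a Hermitian polynomial $h$ with Levi form $R$. We assume that
\begin{equation}\label{psh}
h\circ\gamma\text{ is subharmonic for every holomorphic disc $\gamma$ in }V\cap B.
\end{equation}
Put $X=\{w\in V\cap B\mid h(w)=0\}$.

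\begin{thm}[Rigidity]\label{rigid}
Let $Z$ be a holomorphic martingale with values in $X$. Then, almost surely, $h$ vanishes on the affine span of the path of $Z$.
\end{thm}

The span may depend on the path, as happens for $V=\{w_1w_2=0\}$ and $h=\Real(w_1\bar w_2)$.

\subsection{Preliminaries on null varieties}

A \emph{null variety} is an irreducible algebraic subset of $V$ on which $h$ vanishes. Let $\gamma$ be a holomorphic map from a connected manifold to $V$ with $h\circ\gamma=0$. By polarization, $H((1,\gamma(x)),(1,\gamma(y)))=0$ for all $x,y$. So $h$ vanishes on the affine span of the image, and the Zariski closure of the image is a null variety.

It follows that a maximal null variety is a component of the intersection of $V$ with an affine subspace. The maximal null varieties therefore have bounded degree and form a semialgebraic family. For $x\in X$, let $\Lambda_x$ be the intersection of all those which contain $x$. Write $x\preceq y$ if $x\in\Lambda_y$, or equivalently $\Lambda_x\subset\Lambda_y$. This relation is transitive, and $h$ vanishes on the affine span of each $\Lambda_y$.

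\begin{lem}\label{harnack}
Let $u(y,s)$ be real analytic and plurisubharmonic near $0$ in $\CC^r\times\CC^m$. Suppose that $u(y,s)=0$ whenever $s=0$ or $y\in\RR^r$. Then $u=0$ near $0$.
\end{lem}

\begin{proof}
By restricting to lines we may assume $m=1$. If $u\ne0$, let $u_k$ be its lowest nonzero homogeneous part in $(s,\bar s)$, of degree $k\ge1$. It is plurisubharmonic, being the limit of $\theta^{-k}u(y,\theta s)$ as $\theta\downarrow0$. Put $\mu(y)=\max_{|s|=1}u_k(y,s)\ge0$. Then $|s|^k\mu(y)$ is plurisubharmonic. Substituting $s=e^{g(y)}$ for arbitrary holomorphic $g$ shows that $\log\mu$ is plurisubharmonic or identically $-\infty$. Since $\mu$ vanishes on an open subset of $\RR^r$, which is not pluripolar, we get $\mu=0$. The maximum principle in $s$ now gives $u_k=0$, a contradiction.
\end{proof}

\begin{lem}\label{absorb}
Every null variety $L$ has a proper algebraic subset $L'$ such that $L\subset\Lambda_x$ for all $x\in(L\setminus L')\cap B$.
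\end{lem}

\begin{proof}
Let $A$ be the semialgebraic set of $x\in L\cap B$ which lie on a maximal null variety not containing $L$. Suppose that $A$ is Zariski dense in $L$, and put $r=\dim L$.

The Zariski closure of a connected Nash manifold $S$ has dimension equal to the generic complex rank of $TS+JTS$, since both numbers are the transcendence degree of the coordinate functions on $S$. Hence $A$ contains a totally real Nash submanifold of real dimension $r$ in the regular part of $L$. We use its complexified parametrization as a local coordinate $y\in\CC^r$ on $L$.

For real $y$, choose semialgebraically a maximal null variety $L_y$ which contains the point $y$ and does not contain $L$. On an open set of real $y$, the Chow coordinates of $L_y$ are Nash. So the $L_y$ are specializations of a pointed irreducible variety over an algebraic closure of $\CC(y)$. Resolve its singularities, take local coordinates at a point above the marked point, and specialize near a general real $y$. We obtain a holomorphic map $\gamma(y,s)$ with $\gamma(y,0)=y$ such that, for real $y$, the image of $\gamma(y,\cdot)$ is Zariski dense in $L_y$.

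By the identity theorem $\gamma$ has values in $V$, and after shrinking its domain it has values in $B$. By \eqref{psh} and Lemma \ref{harnack}, $h\circ\gamma=0$. So one null variety contains both $L$ and $L_y$. This contradicts the maximality of $L_y$. We can thus take for $L'$ the Zariski closure of $A$.
\end{proof}

The sets $\Lambda_x$ are cut out by polynomials of some bounded degree. Let $\kappa(x)$ be the vector space of polynomials of at most that degree which vanish on $\Lambda_x$. The map $\kappa$ is semialgebraic.

\begin{lem}\label{strata}
There are semialgebraic sets $X=X_{2N}\supset\dots\supset X_{-1}=\emptyset$, closed in $X$, such that each connected component $S$ of $X_j\setminus X_{j-1}$ is a Nash manifold with the following properties.
\begin{enumerate}
\item On $S$, the map $\kappa$ is a Nash map of constant rank to a single Grassmannian.
\item The form $R$ is positive semidefinite on $HS$, and its null space $\cN\subset HS$ is contained in $\ker d\kappa$.
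\item For $x\in S$, let $Y_x$ be the Zariski closure of the connected component of the fiber of $\kappa|_S$ through $x$. Then $Y_x$ is a null variety. Each point of $S$ has a neighborhood $U$ and a real analytic map $\hat\kappa:U\to\RR^k$ such that, for $x\in S\cap U$, the set $Y_x\cap U$ is a complex manifold on which $\hat\kappa$ is constant, and $\hat\kappa(x)$ determines $Y_x$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction on the dimension, it suffices to obtain these properties on a given Nash manifold $S\subset X$ after removing closed semialgebraic sets of smaller dimension. This is standard for (1). We may also assume that $HS$ and $\cN$ have constant rank.

The complexification $\Sigma$ of $S$ lies in $V$, so $R\ge0$ on $T\Sigma$. Hence $\cN$ lies in the kernel of $R|_{T\Sigma}$, and so in the kernel of the closed form $dd^ch|_S$. Vector fields in the kernel of a closed form are stable under brackets. On a dense open set, the sections of $\cN$ therefore generate a real analytic foliation whose leaves $O$ satisfy $dd^ch|_O=0$, and we may assume that $HO$ has constant rank.

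Each leaf is minimal in the sense of CR geometry, since $\cN\subset HO$ generates $TO$. We claim that $h$ vanishes on its complexification $\Sigma_O$. Tumanov's theorem \cite{Tu}, \cite[Chapter VIII]{BER} says that the small holomorphic discs attached to a minimal generic submanifold, of class $C^1$ up to the boundary, cover a nonempty open set. Let $\gamma$ be such a disc in $\Sigma_O$. Since $d^ch|_O$ is locally exact, Stokes' formula gives $\int\gamma^*dd^ch=0$. So the subharmonic function $h\circ\gamma$ is harmonic. It vanishes on the boundary, hence everywhere, and the claim follows.

Thus $O$ is Zariski dense in a null variety $L$. By Lemma \ref{absorb}, $x\preceq y$ for all $x,y\in O\setminus L'$. Hence $\kappa$ is constant on $O$. The set where $\cN\not\subset\ker d\kappa$ is then semialgebraic with empty interior, and we remove its closure. This gives (2).

We have $Y_x\subset\Lambda_x$, so $Y_x$ is null. After a further removal, $Y_x$ is smooth at $x$, of constant dimension $r$, and
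$$
T_xY_x=\ker d\kappa+J\ker d\kappa .
$$
We may also assume that the equations of $Y_x$ of a fixed large degree depend on $x$ in a Nash way. Let $c\in\RR^k$ be a local coordinate on the space of fibers of $\kappa$ near a given point of $S$. By the implicit function theorem, in a fixed polydisc around that point the varieties $Y_x$ are graphs $y\mapsto\Phi(c,y)$, with $\Phi$ real analytic and holomorphic in $y\in\CC^r$.

We check that $\Phi$ is an immersion at the given point. This amounts to $T_xS\cap T_xY_x=\ker d\kappa$. Write a vector of the intersection as $v_1+Jv_2$ with $v_1,v_2\in\ker d\kappa$. Then $Jv_2\in T_xS$, so $v_2\in HS$. Also $R(v_2,v_2)=0$, because $Y_x$ is null. Hence $v_2\in\cN$, and $Jv_2\in\cN\subset\ker d\kappa$, as required. So $\Phi$ is locally an embedding, and we take for $\hat\kappa$ an extension of $c$ from its image.
\end{proof}

\subsection{The proof of the rigidity theorem}

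Call a compact time interval $I$ \emph{null} if $h$ vanishes on the affine span of $Z(I)$.

\begin{lem}\label{monotone}
Almost surely, $Z_a\preceq Z_b$ for every null interval $[a,b]$. Consequently, if every point of a bounded open interval has a null neighborhood, then the closure of that interval is null.
\end{lem}

\begin{proof}
Fix rational times $v_0<v$, and condition on the path up to time $v$. Suppose that $h$ vanishes on the affine span $E$ of $Z([v_0,v])$. Put $Y_0=V\cap E$. Let $Y_{j+1}$ be the union of the singular locus of $Y_j$ and the sets $L'$ of Lemma \ref{absorb}, where $L$ runs over the components of $Y_j$. Then $Y_j$ is empty for large $j$.

Suppose that $Z([v,b])\subset E$. By (M2), the set of $s\in[v,b]$ with $Z_s\in Y_j$ is empty or an initial interval $[v,b_j]$. While the path is in $Y_j\setminus Y_{j+1}$, it stays in $L\setminus L'$ for one component $L$, and $L\subset\Lambda_{Z_{b_j}}$. Since $L$ is closed, transitivity gives $Z_v\preceq Z_b$. Almost surely this holds for all rational $v_0<v$ and all such $b$.

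Now let $[a,b]$ be null and let $v_0\in(a,b)$ be rational. There is a finite subdivision $v_0=s_0<\dots<s_m=b$ such that the span of $Z([v_0,s])$ is constant for $s\in(s_l,s_{l+1}]$. We have shown that $Z_v\preceq Z_{s_{l+1}}$ for rational $v\in(s_l,s_{l+1})$. The sets $\Lambda_y$ are closed, so we can let $v\downarrow s_l$, use transitivity, and then let $v_0\downarrow a$. This gives $Z_a\preceq Z_b$.

If $[a,b]$ and $[b,b']$ are null, it follows that $Z([a,b'])\subset\Lambda_{Z_{b'}}$, so $[a,b']$ is null. The last assertion follows by compactness and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We show by descending induction on $j$ that, almost surely, every time $s$ with $Z_s\notin X_j$ has a null neighborhood in $[0,\infty)$. For $j=2N$ there is nothing to prove. The case $j=-1$ gives the theorem, by Lemma \ref{monotone}.

Assume the statement for $j$, and let $S$ be a component of $X_j\setminus X_{j-1}$. Cover $S$ by countably many sets $U$ as in Lemma \ref{strata}, with $X_j\cap U=S\cap U$. Let $Z_s\in S\cap U$, and let $I$ be a compact interval which is a neighborhood of $s$ and satisfies $Z(I)\subset U$. By induction and Lemma \ref{monotone}, each component of $I\setminus Z^{-1}(S)$ has null closure. It remains to show that $[s_-,s_+]$ is null, where $s_-$ and $s_+$ are the first and last visits to $S$ during $I$.

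We claim that during $[s_-,s_+]$ the path lies on the manifolds $Y_x\cap U$ with $x\in S\cap U$, and that its directions are tangent to them. Consider first the times at which it is in $S$. The directions lie in $HS$ by (M1). Since $h(Z)=0$, It\^o's formula shows that $R$ has zero trace against the covariance. So the directions lie in $\cN\subset\ker d\kappa\subset T_xY_x$.

Consider next an excursion $(a,b)$ away from $S$, with $Z_a,Z_b\in S$. For rational $v\in(a,b)$ we have
$$
\Lambda_{Z_a}\subset\Lambda_{Z_v}\subset\Lambda_{Z_b}.
$$
These are equalities, since $\kappa(Z_a)$ and $\kappa(Z_b)$ have the same dimension. So $Y_{Z_b}$ is one of finitely many varieties determined by $Z_v$. By (M2) it contains $Z([v,b])$, and hence the whole excursion. Its equations vanish along the excursion, so the directions are tangent to it. The claim is proved.

Since $\hat\kappa$ is constant on each complex manifold $Y_x\cap U$, both $\partial\hat\kappa$ and $\partial\dbar\hat\kappa$ vanish on the directions. By It\^o's formula, $\hat\kappa(Z)$ has neither quadratic variation nor drift on $[s_-,s_+]$, and is therefore constant there. Hence $Z([s_-,s_+])$ lies in a single null variety $Y_x$.
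\end{proof}

\section{Exit times near a fixed smooth boundary}\label{s:exit}

In this section $U$ is a bounded open set, and $\rho$ is a smooth defining function of $\Omega$ near $\overline U$. We put $S_\delta=\{|\rho|<\delta\}$. Our aim is to find large complex manifolds in a strip which a martingale can traverse for a long time.

\subsection{Exit times}

Let $W\subset\CC^n$ be bounded and open. A \emph{walk} in $W$ starts at a point and has a fixed finite number of stages. In each stage one chooses, measurably, a closed ball in a complex $q$-plane which is centered at the current position and contained in $W$. Radius zero is allowed. The walk then follows Brownian motion in that ball until it reaches the boundary sphere. Walks are holomorphic martingales. We put
$$
\tau(W)=\sup\EE|Z_\infty-Z_0|^2,
$$
where the supremum is over all walks $Z$ in $W$.

\begin{lem}\label{exit}
\begin{enumerate}
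\item There is a lower semicontinuous $u:W\to[0,\tau(W)]$ such that $u+|z|^2$ is superharmonic on every complex $q$-plane.
\item Let $Z$ be a walk in any open set, and let $\sigma\le\sigma'$ be stopping times such that $Z$ stays in $W$ on $[\sigma,\sigma')$. Then the conditional expectation of $|Z_{\sigma'}-Z_\sigma|^2$ at time $\sigma$ is at most $\tau(W)$.
\item If $\tau(W)\ge t^2>0$, then $\tau(W\cap B(a,t))\ge t^2/3$ for some $a\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v_0=|z|^2$. Let $v_{k+1}(z)$ be the supremum of the averages of $v_k$ over the boundary spheres of the allowed balls centered at $z$. Here we take the plane directions and the radii from countable dense sets, and include radius zero. The $v_k$ increase, and they are lower semicontinuous by Fatou's lemma. By Borel selection, $v_k(z)-|z|^2$ is approached by walks with $k$ stages, so it is at most $\tau(W)$. The limit $v$ dominates its averages over these spheres, hence over all allowed spheres by Fatou's lemma. This proves (1), with $u=v-|z|^2$.

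The process $v(Z)$ is a bounded supermartingale while $Z$ is in $W$. Together with $|z|^2\le v\le|z|^2+\tau(W)$, this gives (2).

Suppose that (3) fails. Cut a walk in $W$ each time it has moved a distance $t$ from the previous cut. By (2), a piece which has begun has conditional variance at most $t^2/3$, so it is completed with conditional probability at most $1/3$. Summing the geometric series gives $\tau(W)\le t^2/2$, a contradiction.
\end{proof}

\subsection{Boxes}

Fix an integer $d\ge2$. Let $\nu$ be the dimension of the space of holomorphic polynomials on $\CC^n$ of degree at most $d$.

\begin{defn}\label{box}
A \emph{box} with center $a$ and size $t>0$ is a map
$$
F(z)=\bigl((z-a)/t,\ G(z)\bigr)\in\CC^n\times\CC^\nu,
$$
where $G$ is a holomorphic polynomial map of degree at most $d$. The box is \emph{$\delta$-flat} if $|\rho|\le\delta$ on $\{|F|<4\}$. It is \emph{$c$-wide} if the projection of $\{|F|\le3\}$ to some coordinate $q$-plane contains a ball of radius $ct$.
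\end{defn}

No bound is imposed on the coefficients of $G$. We may also allow $G$ to have more than $\nu$ components, since its image always lies in a linear subspace of dimension at most $\nu$, which embeds isometrically in $\CC^\nu$.

\begin{prop}\label{manifolds}
Let $F_i$ be $c$-wide boxes with centers $a_i$ and sizes $t_i$, for a fixed $c>0$. Along a subsequence there are holomorphic maps $g_i$ from the unit ball of $\CC^q$ to $\{|F_i|<4\}$ such that $(g_i-a_i)/t_i$ converges uniformly to a map of rank $q$ at $0$.
\end{prop}

\begin{thm}[Existence of boxes]\label{boxes}
Let $0<\eps<\eps'$. Assume that $(d-1)\eps\ge1$, or that $\rho$ is a polynomial of degree at most $d$. Suppose that $\delta_i\to0$ and $\tau(S_{\delta_i}\cap U)\ge\delta_i^{2\eps}$. Then there are $c,C>0$ such that, for infinitely many $i$, there is a $c$-wide and $C\delta_i$-flat box with center in $U$ and size between $\delta_i^{\eps'}$ and $\delta_i^\eps$.
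\end{thm}

For sums of squares no size is lost.

\begin{thm}[Boxes for sums of squares]\label{sosboxes}
Assume that $\rho=\Real f_0+|f|^2$, where the function $f_0$ and the map $f$ to some $\CC^m$ are holomorphic near $\overline U$. Suppose that $\delta_i\to0$, that $0<t_i^{d+1}\le\delta_i$, and that $\tau(S_{\delta_i}\cap U)\ge t_i^2$. Then there are $c,C>0$ such that, for infinitely many $i$, there is a $c$-wide and $C\delta_i$-flat box with center in $U$ and size $t_i$.
\end{thm}

\subsection{Preliminaries on limits of boxes}

Let $F_i=((z-a_i)/t_i,G_i)$ be a sequence of boxes. The graphs $V_i=F_i(\CC^n)$ have dimension $n$ and bounded degree. By compactness of the Chow variety, a subsequence converges, in the local Hausdorff sense, to an algebraic set $V$ of pure dimension $n$, possibly empty. We always pass to such a subsequence, and we write $\pi$ for the projection $\CC^n\times\CC^\nu\to\CC^n$.

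Near any point of $V$ there are linear coordinates and a polydisc $\Delta'\times\Delta''$, with $\dim\Delta'=n$, such that $V$ avoids $\overline{\Delta'}\times b\Delta''$. For large $i$ so does $V_i$. The parts of $V$ and of $V_i$ in the polydisc are then finite branched covers of $\Delta'$.

\begin{lem}\label{sections}
Suppose that $\pi(V\cap\{|w|\le r\})$ is not contained in an algebraic set of dimension less than $q$. Then there are maps $g_i$ as in Proposition \ref{manifolds}, with values in $\{|F_i|<r+1\}$.
\end{lem}

\begin{proof}
There is a regular point of $V$ in $\{|w|<r+1\}$ near which $\pi|_V$ has rank at least $q$. Choose a small polydisc as above around it, in which $V$ is a graph over $\Delta'$. The branch loci of the $V_i$ lie in hypersurfaces of bounded degree. Along a subsequence, some ball in $\Delta'$ avoids all of them. Over this ball the $V_i$ have holomorphic sections, and these converge to the section of $V$. Restrict them to a suitable small $q$-dimensional ball and compose with $F_i^{-1}$.
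\end{proof}

\begin{lem}\label{limitpsh}
Let $h_i\to h$ be Hermitian polynomials such that $h_i$ is plurisubharmonic on $V_i\cap B$, for a fixed open ball $B$. Then $h$, $V$ and $B$ satisfy \eqref{psh}.
\end{lem}

\begin{proof}
It suffices to treat a general point of a complex curve $\Gamma\subset V\cap B$. At such a point we can choose the polydisc so that $\Gamma$ maps biholomorphically onto a curve $\Gamma'\subset\Delta'$ and is the full preimage of $\Gamma'$ in $V$. The maximum of $h_i$ over the fibers of $V_i\to\Delta'$ is plurisubharmonic. On $\Gamma'$ it converges locally uniformly to $h|_\Gamma$, which is therefore subharmonic.
\end{proof}

\begin{lem}\label{limitmart}
Let $W_i\subset B(a_i,t_i)$ be open sets with $|G_i|\le1$ on $W_i$ and $\tau(W_i)\ge t_i^2/6$. Along a subsequence the following hold.
\begin{enumerate}
\item The images under $F_i$ of suitable walks in $W_i$ converge in law, after a time change, to a holomorphic martingale $Z$ in $V\cap\{|w|\le2\}$. With positive probability, $\pi Z$ is not constant.
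\item The boxes $F_i$ are $c$-wide for a fixed $c>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take walks in $W_i$ of variance at least $t_i^2/7$. Let $Z^i$ be their images under $F_i$, parametrized by their quadratic variation and kept constant after it is exhausted. Their laws are tight, by the Burkholder and Kolmogorov estimates. Since $|Z^i|^2\le2$, the martingale identities pass to a limit $Z$. The expected total quadratic variation of $Z^i$ is at most $2$, so
$$
\EE|\pi Z^i_T-\pi Z^i_0|^2\ge\tfrac17-\tfrac8T .
$$
This proves (1).

For a unit vector $e\in\CC^n$, the function $|z|^2-q|\langle z,e\rangle|^2$ is subharmonic on every complex $q$-plane. It therefore turns $\pi Z^i$, and hence $\pi Z$, into a submartingale. So each eigenvalue of the covariance density of $\pi Z$ is at most $1/q$ times its trace. This density thus has rank at least $q$ whenever it is nonzero. By (M1), applied to a stratification, $\pi Z$ cannot stay in an algebraic set of dimension less than $q$. Lemma \ref{sections} with $r=2$ now gives (2), since a coordinate projection of the limit of $(g_i-a_i)/t_i$ is locally invertible.
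\end{proof}

\subsection{The proofs for boxes}

\begin{proof}[Proof of Proposition \ref{manifolds}]
Along a subsequence, the coordinate plane in Definition \ref{box} is fixed and the rescaled balls converge. So a coordinate projection of $\pi(V\cap\{|w|\le3\})$ contains a ball of $\CC^q$. Apply Lemma \ref{sections} with $r=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boxes}]
We choose a box on which $\rho$ is nearly as small as possible in comparison with a high power of the size. We then show that a box which is not $C\delta$-flat can be improved. The index $i$ is often omitted.

Put $t_0=\delta^\eps$. By Lemma \ref{exit}, there is $a_0\in S_\delta\cap U$ such that $W_0=S_\delta\cap U\cap B(a_0,t_0)$ satisfies $\tau(W_0)\ge t_0^2/3$. Let $P$ be the Taylor polynomial of $\rho$ of degree $d$ at $a_0$. The hypothesis on $d$ gives
\begin{equation}\label{taylor}
\|\rho-P\|_{C^2(B(a_0,5t_0))}\le C\delta .
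\end{equation}
Consider triples $(W,F,M)$, where $F=((z-a)/t,G)$ is a box with $a\in W_0$ and $t\le t_0$, where $W\subset W_0\cap B(a,t)$ is open, and where $M\ge\delta$. Call such a triple \emph{admissible} if
$$
\tau(W)\ge t^2/3,\qquad |G|\le1\text{ on }W,\qquad P=M\cdot h\circ G
$$
for some Hermitian polynomial $h$ on $\CC^\nu$ with $\|h\|\le1$.

Taking for $G$ a fixed multiple of the vector of monomials in $z-a_0$, we get an admissible triple with $t=t_0$ and $M\le C$. Fix an integer $m>1/(\eps'-\eps)$. Choose an admissible triple for which $Mt^{-m}$ is at most twice its infimum, which is positive. Then $\delta t^{-m}\le2Ct_0^{-m}$, so $t\ge\delta^{\eps'}$ for large $i$.

By Lemma \ref{limitmart}, the chosen boxes are $c$-wide along a subsequence. On $\{|F|<4\}$ we have $|\rho|\le17M+C\delta$. So it suffices to show that $M/\delta$ is bounded. Suppose instead that $M/\delta\to\infty$ along a subsequence. We may assume that $h_i\to h$ and that Lemma \ref{limitmart} applies. We regard $h_i$ and $h$ also as functions on $\CC^n\times\CC^\nu$.

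First we verify the hypotheses of Theorem \ref{rigid} with $B=\{|w|<3\}$. Split a vector $\xi$ into its complex tangential and normal parts at the nearest boundary point. Pseudoconvexity then gives, near $\overline U$,
$$
\sum_{j,k}\rho_{j\bar k}\xi_j\bar\xi_k\ge-C|\xi|\,|\partial\rho(\xi)|-C|\rho|\,|\xi|^2 .
$$
On $\{|F|<3\}$ we have $|\xi|\le t|dF(\xi)|$. By \eqref{taylor} we also have $|\rho|\le CM$ and $|\partial\rho(\xi)|\le CM|dF(\xi)|$ there. Using \eqref{taylor} once more, we find that the Levi form of $P$ at $\xi$ is at least $-CMt|dF(\xi)|^2$. So $h_i+Ct_i|w|^2$ is plurisubharmonic on $V_i\cap B$, and Lemma \ref{limitpsh} gives \eqref{psh}. Moreover $|h_i\circ G_i|\le C\delta_i/M_i\to0$ on $W_i$, so $h(Z)=0$. By Theorem \ref{rigid}, $h$ almost surely vanishes on the affine span $E_s$ of $Z([0,s])$, for every $s$.

Next we bring this information back to the sets $W_i$. The space $E_s$ changes only finitely many times, and $\pi Z$ moves with positive probability. So there are rational times $s<s'$ and a number $\beta\in(0,1)$ such that, with probability greater than $\beta$,
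\begin{equation}\label{event}
Z([s,s'])\subset E_s\quad\text{and}\quad|\pi Z_{s'}-\pi Z_s|>\beta .
\end{equation}
Let $0<r<1$; note that $\beta$ does not depend on $r$. The affine subspaces of $\CC^\nu$ on which $h$ vanishes and which meet the closed unit ball form a compact family. We can therefore find finitely many of them, say $E^j$, and disjoint Borel sets $A_j$ of paths on $[0,s]$, such that the event \eqref{event} is almost surely contained in the union over $j$ of the events
\begin{equation}\label{events}
Z|_{[0,s]}\in A_j,\quad \max_{s\le v\le s'}\dist(Z_v,\CC^n\times E^j)<r,\quad|\pi Z_{s'}-\pi Z_s|>\beta .
\end{equation}
Replace the $A_j$ by compact subsets of nearly the same measure, and then by disjoint open neighborhoods of these. The union of the events \eqref{events} is now open and has probability greater than $\beta/2$. So the same holds with $Z^i$ in place of $Z$, for large $i$.

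Put $W^j=\{z\in W\mid\dist(G(z),E^j)<r\}$. By Lemma \ref{exit}(2) and Chebyshev's inequality, the $j$th event for $Z^i$ has probability at most $\tau(W^j)/(\beta t)^2$ times the probability that $Z^i|_{[0,s]}\in A_j$. The $A_j$ are disjoint, so for some $j$ and infinitely many $i$,
$$
\tau(W^j)\ge(\theta t)^2,\qquad\text{where }\theta=(\beta^3/2)^{1/2}.
$$
By Lemma \ref{exit}(3), there is $a'\in W^j$ such that $W'=W^j\cap B(a',\theta t)$ satisfies $\tau(W')\ge(\theta t)^2/3$.

Finally we construct a better box. Let $\eta(w)$ be $w$ minus its orthogonal projection to $E^j$, which is a complex affine function of $w\in\CC^\nu$. Put
$$
G'=\tfrac1{\sqrt2}\bigl(G,\ r^{-1}\eta\circ G\bigr),\qquad F'=\bigl((z-a')/(\theta t),\ G'\bigr).
$$
Then $|G'|\le1$ on $W'$. Since $h$ vanishes on $E^j$, we have $h(w)=h(w)-h(w-\eta(w))$, and every term in the expansion of the right side contains $\eta(w)$ or its conjugate. Also $\|h_i-h\|\le r$ for large $i$. It follows that
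$$
P=C_1rM\cdot h'\circ G'
$$
with $\|h'\|\le1$ and an absolute constant $C_1$. For large $i$ we have $C_1rM\ge\delta$, so $(W',F',C_1rM)$ is admissible. Its value of $Mt^{-m}$ is $C_1r\theta^{-m}$ times that of the chosen triple. For $r$ small enough this factor is less than $1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sosboxes}]
By Lemma \ref{exit}, there is $a\in S_\delta\cap U$ such that $W=S_\delta\cap U\cap B(a,t)$ satisfies $\tau(W)\ge t^2/3$. Take a walk $Z$ in $W$, starting at some point $b$, of variance at least $\frac34\tau(W)$. Write
$$
\rho=\rho(b)+\Real\ell+|f-f(b)|^2,
$$
with $\ell$ holomorphic and $\ell(b)=0$. Stop the walk at the first time $\sigma$ at which $|f-f(b)|^2=16\delta$ or $|\ell|=100\delta$.

Taking expectations gives $\EE|f(Z_\sigma)-f(b)|^2\le2\delta$. Up to time $\sigma$ we have $|\Real\ell|\le18\delta$. Since $\EE\,\ell(Z_\sigma)^2=0$, this gives $\EE|\ell(Z_\sigma)|^2\le648\delta^2$. So $\sigma$ is finite with probability at most $1/4$. By Lemma \ref{exit}(2), the variance gained after $\sigma$ is at most $\tau(W)/4$, and hence
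$$
W'=\{z\in W\mid |f(z)-f(b)|^2<16\delta,\ |\ell(z)|<100\delta\}
$$
satisfies $\tau(W')\ge\tau(W)/2\ge t^2/6$.

Let $G$ be a small fixed multiple of the Taylor polynomial of degree $d$ at $a$ of the map $(\delta^{-1/2}(f-f(b)),\ \delta^{-1}\ell)$. The remainder is uniformly bounded on $B(a,4t)$, because $t^{d+1}\le\delta$. So $|G|\le1$ on $W'$, and the box $((z-a)/t,G)$ is $C\delta$-flat. It is $c$-wide along a subsequence by Lemma \ref{limitmart}.
\end{proof}

\section{Rationality for real analytic boundaries}\label{s:rat}

We now combine Section \ref{s:exit} with Catlin's two conditions, which we recall first.

\subsection{Catlin's conditions}

\begin{prop}[\cite{C83}]\label{necessary}
Suppose that a subelliptic estimate of order $\eps$ holds on $U$. Let $s_i\to0$, and let $g_i$ be holomorphic maps from the ball of radius $s_i$ in $\CC^q$ to a fixed compact subset of $U$. Assume that $|dg_i|\le C$, that some $q\times q$ minor of $dg_i(0)$ has modulus at least $c>0$, and that $|\rho\circ g_i|\le Cs_i^{\eta}$ with $\eta>0$. Then $\eps\le1/\eta$.
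\end{prop}

Let $H_q(\lambda)$ denote the least trace of the complex Hessian of $\lambda$ on a complex $q$-plane.

\begin{prop}[\cite{C87}, Theorem 2.2; see also \cite{KZ}]\label{sufficient}
Let $U$ be a neighborhood of $p\in b\Omega$ and let $0<\eps\le1/2$. Suppose that for all small $\delta$ there are smooth functions $\lambda_\delta$ on $U\cap\overline\Omega$, bounded uniformly in $\delta$, with $H_q(\lambda_\delta)\ge0$ everywhere and $H_q(\lambda_\delta)\ge c\delta^{-2\eps}$ in $S_\delta$. Then a subelliptic estimate of order $\eps$ holds near $p$.
\end{prop}

\subsection{The rationality theorems}

These are the main results of the paper.

\begin{thm}[Rationality]\label{rational}
If $b\Omega$ is real analytic near $p$, then $\eps_q(p)$ is rational. If all of $b\Omega$ is real analytic, then $\eps_q$ takes finitely many values on $b\Omega$, and its level sets are subanalytic.
\end{thm}

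\begin{thm}[Uniformity]\label{uniform}
For all $n$ and $d$ there is a finite set of rational numbers which contains $\eps_q(p)$ whenever $\Omega\subset\CC^n$ has, near $p$, a polynomial defining function of degree at most $d$. There is an algorithm which computes $\eps_q(p)$ when the coefficients of the polynomial and the coordinates of $p$ are algebraic numbers.
\end{thm}

\begin{thm}[Attainment]\label{attained}
Suppose that $\Omega$ has a defining function $\Real f_0+\sum_{j=1}^m|f_j|^2$ near $p$, with $f_0,\dots,f_m$ holomorphic, and that $\eps_q(p)>0$. Then a subelliptic estimate of order $\eps_q(p)$ holds near $p$.
\end{thm}

\subsection{Proofs of the rationality theorems}

\begin{lem}\label{weights}
Let $U$ be a neighborhood of $p\in b\Omega$. If $\tau(S_\delta\cap U)\le C\delta^{2\eps}$ for some $\eps>0$ and all small $\delta$, then $\eps\le1/2$ and a subelliptic estimate of order $\eps$ holds near $p$.
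\end{lem}

\begin{proof}
The set $S_\delta\cap U$ contains a tangential $q$-dimensional ball of radius $c\sqrt\delta$, so $\eps\le1/2$.

Let $\mathbf n$ be the outer unit normal at $p$, and put
$$
\psi(z)=-\log\bigl(\delta^{-1}\dist(z-\delta\mathbf n,b\Omega)\bigr).
$$
For a fixed small neighborhood $U'$ of $p$, this function is smooth on $U'\cap\overline\Omega$, and it is plurisubharmonic there by Oka's lemma. It satisfies $|\psi+\log(1+|\rho|/\delta)|\le C_2$. Put $A=e^{2C_2+5}$.

Take the function $u$ of Lemma \ref{exit}(1) for $S_{2A\delta}\cap U$. By mollifying $-u$ and dividing by a fixed multiple of $\delta^{2\eps}$, we obtain a smooth $\lambda$ on $S_{A\delta}\cap U'$ with $|\lambda|\le1$ and $H_q(\lambda)\ge c\delta^{-2\eps}$. Choose a smooth convex $\chi$ which vanishes on $(-\infty,-C_2-3]$ and has $\chi'\ge1$ on $[-C_2-2,\infty)$. The function $\chi(\lambda+\psi)$ vanishes near $\rho=-A\delta$. Its extension by zero satisfies the hypotheses of Proposition \ref{sufficient}.
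\end{proof}

Assume from now on that $\rho$ is real analytic near $p$, and fix $d$. For small $r>0$, and for $c,\delta>0$, let $T(p,r,c;\delta)$ be the supremum of the sizes $t\le r$ of the $c$-wide, $\delta$-flat boxes with center in $B(p,r)$. We set it equal to $0$ if there are none.

A box has finitely many coefficients, and Definition \ref{box} is a first order condition on them. So $T$ is globally subanalytic in all its arguments, for $p$ in a compact subanalytic part of the real analytic boundary. We use the following fact \cite[Proposition 5.2]{Mi}: for a globally subanalytic family of functions of $\delta$, there is a finite set of rational numbers such that each member either vanishes for small $\delta>0$ or is asymptotic to $C\delta^e$, with $C\ne0$ and $e$ in that set.

Let $e(p,r,c)\ge0$ be this exponent for $T(p,r,c;\cdot)$, with the value $\infty$ in the vanishing case. It takes finitely many values, and each level set is globally subanalytic. The minimum over $c$ is monotone in $r$, hence constant for small $r$. We put
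\begin{equation}\label{exponent}
e(p)=\min_{c>0}e(p,r,c)\qquad\text{for small }r .
\end{equation}

\begin{prop}\label{formula}
Suppose that $(d-1)\eps_q(p)\ge1$, or that $\rho$ is a polynomial of degree at most $d$. Then $\eps_q(p)=e(p)$.
\end{prop}

\begin{proof}
Let $\eps_q(p)<\eps<\eps'$, and let $r$ be small. By Lemma \ref{weights}, there is a sequence $\delta_i\to0$ with $\tau(S_{\delta_i}\cap B(p,r))\ge\delta_i^{2\eps}$. Theorem \ref{boxes} gives $T(p,r,c;C\delta_i)\ge\delta_i^{\eps'}$ for some $c,C$ and infinitely many $i$. So $e(p)\le\eps'$, and hence $e(p)\le\eps_q(p)$.

Conversely, suppose that an estimate of order $\eps$ holds on a neighborhood $U$ of $p$. Choose $r$ small with $\overline{B(p,5r)}\subset U$, and choose $c$ with $e(p,r,c)=e(p)$. Let $e'>e(p)$. There are $\delta_i\to0$ and $c$-wide, $\delta_i$-flat boxes with centers in $B(p,r)$ and sizes $t_i$ satisfying $\delta_i^{e'}\le t_i\le r$. Take $g_i$ as in Proposition \ref{manifolds}, and consider $\zeta\mapsto g_i(\zeta/t_i)$ on the ball of radius $s_i=\delta_i^{e'}/2$. By the Cauchy estimates, these maps satisfy the hypotheses of Proposition \ref{necessary} with $\eta=1/e'$. So $\eps\le e'$, and hence $\eps_q(p)\le e(p)$.
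\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
If $\eps_q(p)=0$, it is rational. Otherwise choose $d$ with $(d-1)\eps_q(p)\ge1$ and apply Proposition \ref{formula}.

Suppose that all of $b\Omega$ is real analytic. By \cite{Ko} and \cite{DF}, a subelliptic estimate holds near every boundary point. By compactness, $\eps_q$ has a positive lower bound. So one value of $d$ serves for all $p$, and $\eps_q=e$ on $b\Omega$. By \eqref{exponent}, this function has finitely many values and subanalytic level sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
We may assume $d\ge2$. Use boxes of degree $d$, and treat the coefficients of $\rho$ as further arguments of $T$. Then $T$ is a single semialgebraic function, defined over $\mathbb Q$, and only finitely many exponents occur. Proposition \ref{formula} gives the first assertion.

For integers $k\ge0$ and $l>0$, the equality $e(p,r,c)=k/l$ says that $T^l/\delta^k$ stays between two positive constants for small $\delta$. Similarly, $e(p,r,c)\ge k/l$ says that this quotient stays bounded. So $e(p)=k/l$ is an explicit first order statement about the real field, which can be decided by Tarski's theorem. It suffices to test the nonnegative rational numbers in turn.
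\end{proof}

\begin{proof}[Proof of Theorem \ref{attained}]
Put $\eps=\eps_q(p)$, take $d\ge1+2/\eps$, and take $r$ small enough for \eqref{exponent}. By Lemma \ref{weights}, it suffices to show that $\tau(S_\delta\cap B(p,r))=O(\delta^{2\eps})$.

If this fails, there are $\delta_i\to0$ and $t_i\le\delta_i^{\eps/2}$ with
$$
t_i/\delta_i^\eps\to\infty\qquad\text{and}\qquad\tau(S_{\delta_i}\cap B(p,r))\ge t_i^2 .
$$
Theorem \ref{sosboxes} gives $T(p,r,c;C\delta_i)\ge t_i$ for some $c,C$ and infinitely many $i$. On the other hand, $e(p,r,c)\ge\eps$ by Proposition \ref{formula}, so $T(p,r,c;\delta)=O(\delta^\eps)$. This is a contradiction.
\end{proof}

The basic form given in the introduction is contained in Theorem \ref{rational}. The sum of squares hypothesis enters Theorem \ref{attained} only through Theorem \ref{sosboxes}. A version of Theorem \ref{boxes} in which the size drops by only a constant factor would therefore give attainment on every real analytic boundary.

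\begin{thebibliography}{99}

\bibitem{BER} M.~S. Baouendi, P.~Ebenfelt, and L.~P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BS} S.~Bu and W.~Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{C83} D.~Catlin, \emph{Necessary conditions for subellipticity of the $\dbar$-Neumann problem}, Ann. of Math. \textbf{117} (1983), 147--171.

\bibitem{C87} D.~Catlin, \emph{Subelliptic estimates for the $\dbar$-Neumann problem on pseudoconvex domains}, Ann. of Math. \textbf{126} (1987), 131--191.

\bibitem{CD} D.~Catlin and J.~P. D'Angelo, \emph{Subelliptic estimates}, Complex Analysis, Trends in Mathematics, Birkh\"auser, 2010, pp.~75--94.

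\bibitem{DA} J.~P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. \textbf{115} (1982), 615--637.

\bibitem{DF} K.~Diederich and J.~E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{107} (1978), 371--384.

\bibitem{Ed} G.~A. Edgar, \emph{Complex martingale convergence}, Banach Spaces, Lecture Notes in Math., vol. 1166, Springer, 1985, pp.~38--59.

\bibitem{FS} J.~E. Forn{\ae}ss and N.~Sibony, \emph{Construction of P.S.H. functions on weakly pseudoconvex domains}, Duke Math. J. \textbf{58} (1989), 633--655.

\bibitem{KZ} T.~V. Khanh and G.~Zampieri, \emph{Regularity of the $\dbar$-Neumann problem at point of infinite type}, J. Funct. Anal. \textbf{259} (2010), 2760--2775.

\bibitem{KiZ} S.-Y. Kim and D.~Zaitsev, \emph{Triangular resolutions and effectiveness for holomorphic subelliptic multipliers}, Adv. Math. \textbf{387} (2021).

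\bibitem{Ko} J.~J. Kohn, \emph{Subellipticity of the $\dbar$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. \textbf{142} (1979), 79--122.

\bibitem{Mc} J.~D. McNeal, \emph{Convex domains of finite type}, J. Funct. Anal. \textbf{108} (1992), 361--373.

\bibitem{Mi} C.~Miller, \emph{Expansions of the real field with power functions}, Ann. Pure Appl. Logic \textbf{68} (1994), 79--94.

\bibitem{RY} D.~Revuz and M.~Yor, \emph{Continuous martingales and Brownian motion}, third ed., Springer, 1999.

\bibitem{RS} L.~P. Rothschild and E.~M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. \textbf{137} (1976), 247--320.

\bibitem{Si} N.~Sibony, \emph{Une classe de domaines pseudoconvexes}, Duke Math. J. \textbf{55} (1987), 299--319.

\bibitem{Siu} Y.-T. Siu, \emph{Effective termination of Kohn's algorithm for subelliptic multipliers}, Pure Appl. Math. Q. \textbf{6} (2010), 1169--1241.

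\bibitem{Tu} A.~E. Tumanov, \emph{Extension of CR-functions into a wedge from a manifold of finite type}, Mat. Sb. \textbf{136} (1988), 128--139.

\end{thebibliography}

\end{document}
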